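\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\APS}{\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}}
\newcommand{\MS}{M\cS_p}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Schur approximation and non-commutative $L^p$-spaces]{Approximation by Schur multipliers does not imply the approximation property of non-commutative $L^p$-spaces}
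\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a discrete group and $1<p<\infty$. Lafforgue and de la Salle showed that if $L^p(\cL G)$ has the completely bounded approximation property, then the constant function $1$ on $G$ is a pointwise limit of finitely supported Schur multipliers that are uniformly completely bounded on the Schatten class $\cS_p$. We prove that the converse is false for every $p\neq 2$.

We construct a finitely generated exact group $\Gamma$ that has this Schur approximation property, with constant $1$, for all $1<p<\infty$, and such that $L^p(\cL\Gamma)$ fails Grothendieck's approximation property for all $p\neq2$. Hence Schur approximation does not transfer to Fourier approximation, even if one may change both the symbols and the exponent.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares two ways of approximating the identity on a discrete group $G$, one by Schur multipliers and one by operators on the non-commutative $L^p$-space of the group von Neumann algebra $\cL G$.

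A function $\phi:G\to\C$ is the symbol of a Fourier multiplier $T_\phi:\lambda_g\mapsto\phi(g)\lambda_g$ on $L^p(\cL G)$, and of a Schur multiplier $M_\phi:(a_{g,h})\mapsto(\phi(g^{-1}h)a_{g,h})$ on $\cS_p(\ell^2G)$. Following Lafforgue and de la Salle \cite{LafSal}, we say that $G$ has $\APS$ if there are finitely supported functions $\phi_k$ that converge pointwise to $1$ and such that the $M_{\phi_k}$ are uniformly completely bounded on $\cS_p(\ell^2 G)$. For $1<p<\infty$ this property is necessary for $L^p(\cL G)$ to have the completely bounded approximation property (CBAP) \cite[Corollary 3.13]{LafSal}. That is how the CBAP was disproved for higher rank lattices in \cite{LafSal}, \cite{Laa}, \cite{LaaSal}.

It has remained open whether the condition is also sufficient.

\begin{question}\label{Que-One}
Let $1<p<\infty$ and let $G$ be a discrete group with $\APS$. Does $L^p(\cL G)$ have the CBAP?
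\end{question}

For $p=\infty$ the analogous statement is true, because $T_\phi$ and $M_\phi$ have the same completely bounded norm \cite{BozFen84}. For finite $p$, Neuwirth and Ricard \cite{NeuRic} proved that the two norms agree on amenable discrete groups. Caspers and de la Salle \cite{CasSal} extended this to amenable locally compact groups and asked whether it holds for all groups. Their first motivation was that Question \ref{Que-One} would then have a positive answer, so that $\APS$ could be read off from $\cL G$.

Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW} recently showed that the equality of norms fails on free groups, for every $1<p\ne2<\infty$. As they point out, this leaves Question \ref{Que-One} open. Indeed, one is free to choose other symbols, and free groups have both approximation properties. The question gained further interest when Lai and Liu \cite{LaiLiu} proved that $\SL_3(\Z)$ has $\APS$ for $4/3\leq p\leq4$.

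Our main result answers Question \ref{Que-One} negatively, for all $p\neq2$ at once.

\begin{thm}\label{Thm-Main}
There is a finitely generated exact group $\Gamma$ with the following two properties.
\begin{enumerate}[(i)]
\item\label{item=Schur} There are finitely supported functions $\phi_k:\Gamma\to\C$ that converge pointwise to $1$ and satisfy $\|M_{\phi_k}\|_{\mathcal{CB}(\cS_p(\ell^2\Gamma))}\to1$ for every $1<p<\infty$.
\item\label{item=Fourier} For every $1<p<\infty$ with $p\neq2$, the Banach space $L^p(\cL\Gamma)$ does not have Grothendieck's approximation property. In particular it has neither the CBAP nor the operator space approximation property.
\end{enumerate}
\end{thm}

So Schur approximation at all finite exponents does not imply Fourier approximation at a single exponent other than $2$. By \cite{JunRua}, $\Gamma$ also fails the approximation property (AP) of Haagerup and Kraus \cite{HaaKra}. Hence the implication from AP to $\APS$ proved in \cite{LafSal} cannot be reversed, even if $\APS$ is assumed for all $1<p<\infty$. The theorem does not decide whether $\APS$ is an invariant of $\cL G$. It shows that this cannot be proved by identifying $\APS$ with the CBAP.

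Operator algebraic spaces without Grothendieck's property go back to Szankowski \cite{Sza}. Recent examples are $C^*_r(\SL_3(\Z))$ \cite{SLthree} and, for each $p\neq2$, the $L^p$-space of a finite von Neumann algebra \cite{HuaXu}. The point of Theorem \ref{Thm-Main} is that \eqref{item=Fourier} is compatible with \eqref{item=Schur}.

Let us describe the construction. As in \cite{Enf} and \cite{LafSal}, the obstruction to approximation is a sequence of probability measures $w_n$ on the group that escapes to infinity and is Cauchy for a nuclear norm. In a higher rank group, each step from $w_n$ to $w_{n+1}$ is controlled by Schur multipliers. We need infinitely many steps that are small for operators on $L^p$ and large for Schur multipliers. The projection onto words of length $N$ in a free product provides one such step: it is uniformly bounded as a Schur multiplier \cite{GPPW}, and not as a Fourier multiplier. The difficulty is to link these steps together without destroying the Schur multipliers that detect them.

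We do this in an amalgamated free product $A\ast_CB$. The group $B$ is essentially a direct sum of blocks. When the $n$-th block receives the uniform measure on a large finite subgroup, it produces the uniform measure on a central subgroup $Z_n$, at a small cost in nuclear norm. The locally finite group $A$ turns $Z_n$ into the finite subgroup needed by the next block. Most blocks are Heisenberg groups. A sparse sequence of them is built on a tree, and there the production of $Z_n$ is blocked by a Schur multiplier. These multipliers then extend to the amalgam.

The Fourier estimate on free products is Theorem \ref{Thm-Spheres}. For $p>3$ it is due to Bo\.zejko and Fendler \cite{BozFen06}. We need it for all $p>2$. Its proof is a moment computation that is independent of the rest of the paper, so we postpone it to the end and use only its statement.

The paper is organized as follows. Section \ref{Sect=preliminaries} fixes notation and gives a criterion for each half of Theorem \ref{Thm-Main}. Section \ref{Sect=amalgams} constructs Schur multipliers on amalgamated free products. Section \ref{Sect=nuclear} contains the estimates on nuclear norms. In Section \ref{Sect=blocks} we construct the pieces of $A$ and $B$, and in Section \ref{Sect=group} we assemble them and prove Theorem \ref{Thm-Main}. Section \ref{Sect=spheres} proves Theorem \ref{Thm-Spheres}.

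\section{Preliminaries}\label{Sect=preliminaries}

We set up the two norms that are compared in this paper.

\subsection{General notation}
Groups are countable and discrete unless stated otherwise, and $p'$ is the conjugate exponent of $p$. We identify $\C[G]$ with the finitely supported functions on $G$ and with a subalgebra of $\cL G$, and we write $g$ for $\lambda_g$. The trace of $\cL G$ is $\tau$, and $\langle x,y\rangle=\tau(xy^*)$. For a finite subgroup $K$ we put $e_K=|K|^{-1}\sum_{k\in K}k$. This is both a projection and a probability measure.

The abbreviation AP always refers to the Haagerup--Kraus property of groups. It holds for amenable groups and free groups, and for the automorphism group of a locally finite regular tree \cite{Szw}. In the class of locally compact groups it passes to closed subgroups and to extensions \cite{HaaKra}. In the discrete case it passes to increasing unions.

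\subsection{Schur multipliers}
For a kernel $k:I\times J\to\C$, we write $\|k\|_{\MS}$ for the completely bounded norm of the Schur multiplier with symbol $k$ on $\cS_p(\ell^2J,\ell^2I)$. We use the following standard facts, see \cite[Section 1]{LafSal}. This norm is submultiplicative, dominates the supremum norm, and is lower semicontinuous for pointwise convergence. It is a non-decreasing function of $|1/p-1/2|$. For maps $\alpha,\beta$ and bounded functions $a,b$,
\begin{equation}\label{eq=pullback}
\big\|\big(a(i)k(\alpha(i),\beta(j))b(j)\big)_{i,j}\big\|_{\MS}\leq\|a\|_\infty\|k\|_{\MS}\|b\|_\infty .
\end{equation}
We call the indicator function of a relation $\alpha(i)=\beta(j)$, where $\alpha,\beta$ are partially defined maps, an \emph{equality kernel}. By \eqref{eq=pullback} it has norm at most $1$.

For $\phi:G\to\C$, $\|\phi\|_{\MS}$ is the norm of the kernel $\phi(g^{-1}h)$. It does not increase under left or right translation, restriction to a subgroup, extension by zero from a subgroup, or composition with a homomorphism. It equals $\phi(1)$ if $\phi$ is positive definite.

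The next lemma is taken from \cite{GPPW}. We recall the proof.

\begin{lemma}\label{lemma=tree}
For $1<p<\infty$ there is a constant $C_p$ such that $\|1_{d(x,y)=N}\|_{\MS}\leq C_p$ for every tree and every $N\ge0$.
\end{lemma}
\begin{proof}
Fix a root $o$. Let $E_j(x,y)=1$ if $x=y$ or if the geodesics $[o,x]$ and $[o,y]$ share at least $j$ edges, and $E_j(x,y)=0$ otherwise. The corresponding multipliers are trace preserving conditional expectations onto a decreasing sequence of algebras. For $|z|=1$ and $x\neq y$,
\[
z^{d(x,y)}=z^{d(o,x)}z^{d(o,y)}\sum_{j\geq0}z^{-2j}(E_j-E_{j+1})(x,y).
\]
Martingale transforms are completely bounded on $\cS_p$ \cite{PisXu}, so $\|z^d\|_{\MS}\leq C_p$. Integrate against $z^{-N}$.
\end{proof}

\subsection{Approximation by Schur multipliers}
By \cite[Corollary 3.12]{LafSal}, if $G$ has AP and $1<p<\infty$, then $1$ is a pointwise limit of finitely supported functions whose $\MS$-norms tend to $1$.

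Let $\cA_p(G)$ be the vector space of pointwise limits of $\MS$-bounded sequences of finitely supported functions. The following lemma is a variant of the fact, proved in \cite{LafSal}, that the constant in $\APS$ is always $1$ for discrete groups.

\begin{lemma}\label{lemma=closure}
Let $p$ be an even integer, $\phi\in\cA_p(G)$, $F\subset G$ finite and $\epsilon>0$. There is a finitely supported $\psi$ with $\psi=\phi$ on $F$ and $\|\psi\|_{\MS}\leq\|\phi\|_{\MS}+2\epsilon$. Consequently $\cA_p(G)$ is closed under pointwise limits of $\MS$-bounded sequences.
\end{lemma}
\begin{proof}
We write $\|\cdot\|$ for $\|\cdot\|_{\MS}$. Dirac functions have norm $1$. So there is $R$ such that, on any finite set, $\phi$ agrees with a finitely supported function of norm at most $R$.

Let $\alpha$ be supported in a finite symmetric set $F_0$. Choose $\beta$ finitely supported with $\|\beta\|\leq R$ and $\beta=\phi$ on $F\cup F_0^{p-1}$. Let $x$ be a finite matrix with matrix entries, and put $a=M_\alpha x$, $b=M_\beta x$. The coefficient of $t$ in the polynomial $\|a+tb\|_p^p$ is $p\,\mathrm{Re}\,\Tr(b(a^*a)^{p/2-1}a^*)$. It only involves the entries $b_{g,h}$ with $g^{-1}h\in F_0^{p-1}$, so $b$ can be replaced there by $M_\phi x$. By H\"older's inequality, for $0\leq t\leq1$,
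\[
\|\alpha+t\beta\|^p\leq\|\alpha\|^p+pt\|\alpha\|^{p-1}\|\phi\|+t^2(\|\alpha\|+R)^p .
\]
Take an integer $n$ with $pn\epsilon^p\geq(2R)^p$. Put $\alpha_0=0$ and $\alpha_{k+1}=\alpha_k+\beta_k/n$ for $k<n$, where $\beta_k$ is chosen as above for $\alpha=\alpha_k$. Then $\|\alpha_k\|\leq R$. The numbers $c_k=\epsilon+k(\|\phi\|+\epsilon)/n$ satisfy
\[
c_{k+1}^p\geq c_k^p+\frac pnc_k^{p-1}\|\phi\|+\frac{p\epsilon^p}n ,
\]
so $\|\alpha_k\|\leq c_k$ by induction. We take $\psi=\alpha_n$. The last assertion follows by a diagonal argument.
\end{proof}

\subsection{Nuclear norms}\label{subsect=nuclear}
Let $2<p<\infty$. For a bounded operator $T$ on $L^p(\cL G)$ and $w\in\C[G]$, we put
\[
\phi_T(g)=\langle T(g),g\rangle,\qquad w[T]=\sum_gw(g)\phi_T(g).
\]
For an integer $d\geq1$, let $\nu_{p,d}(w)$ be the supremum of $|w[T]|$ over all $T$ such that $T\otimes\id$ is a contraction on $L^p(\cL G\otimes M_d)$. We abbreviate $\nu_p=\nu_{p,1}$. The norm $\nu_{p,d}$ decreases with $d$, and
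\begin{equation}\label{eq=nu}
\nu_{p,d}(w)\leq\|w\|_{\ell^1},\quad\nu_{p,d}(awb)\leq\|a\|_{\ell^1}\nu_{p,d}(w)\|b\|_{\ell^1},\quad\nu_{p,d}(w^*)=\nu_{p,d}(w).
\end{equation}
For the last two, replace $T$ by $x\mapsto a^{-1}T(axb)b^{-1}$ with $a,b\in G$, and by $x\mapsto T(x^*)^*$. If $w$ is supported in a subgroup, composing with the conditional expectation shows that $\nu_{p,d}(w)$ may be computed in that subgroup.

\begin{lemma}\label{lemma=criterion}
Let $w_n\in\C[G]$ be probability measures with $\max_gw_n(g)\to0$. Assume that $\sum_n\nu_p(w_{n+1}-w_n)<\infty$ for every $2<p<\infty$. Then $G$ has a finitely generated subgroup $\Gamma$ that satisfies \eqref{item=Fourier} of Theorem \ref{Thm-Main}.
\end{lemma}
\begin{proof}
Choose $n_1$ with $\sum_{n\geq n_1}\nu_4(w_{n+1}-w_n)<1$, and let $\Gamma$ be generated by the support of $w_{n_1}$. The conditional expectation $\mathbb E$ onto $\cL\Gamma$ is a contraction on every $L^p$, and $w_n[\mathbb E]=w_n(\Gamma)$. Hence $\lim_nw_n(\Gamma)>0$.

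Let $p>2$ and $X=L^p(\cL G)$. This space is reflexive, so $B(X)$ is the dual of the projective tensor product $X\widehat\otimes X^*$. The functional $T\mapsto w[T]$ is an element of $X\widehat\otimes X^*$ of norm $\nu_p(w)$. Therefore $u(T)=\lim_nw_n[T]$ is given by an element of $X\widehat\otimes X^*$, and is continuous for uniform convergence on compact sets \cite[Section 1.e]{LinTza}. If $T$ has finite rank then $\phi_T\in c_0(G)$, so $u(T)=0$. If $L^p(\cL\Gamma)$ had the approximation property, $\mathbb E$ would be a limit of finite rank operators, uniformly on compact sets. This contradicts $u(\mathbb E)>0$. The case $p<2$ follows, since a space whose dual has the approximation property has it too.
\end{proof}

\section{Schur multipliers on amalgamated free products}\label{Sect=amalgams}

In this section $G=G_0\ast_CG_1$, where $C$ is a proper subgroup of both factors. We show that multipliers on the factors can be combined as soon as their supports are transverse to $C$. As in the Khintchine inequalities of \cite{RicXu}, the idea is to cut a word at one of its letters.

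\begin{dfn}
Let $D$ be a subgroup of $C$. A function on $G_i$ is \emph{$D$-admissible} if it is left and right $D$-invariant, vanishes on $C$, and if its support meets each coset $gC$ in at most one coset $g'D$, and each coset $Cg$ in at most one coset $Dg'$.
\end{dfn}

\begin{prop}\label{prop=amalgam}
Let $\phi_i:G_i\to\C$ be $D$-admissible with $\|\phi_i\|_{\MS}\leq R$, and let $l\geq1$. Put $\Phi(g)=\phi_{i_1}(g_1)\cdots\phi_{i_l}(g_l)$ if $g=g_1\cdots g_l$ with $g_t\in\supp\phi_{i_t}$ and $i_1,\dots,i_l$ alternating. Put $\Phi(g)=0$ if there is no such decomposition. Then $\Phi$ is well defined and $\|\Phi\|_{\MS}\leq2lR^l$.
\end{prop}
\begin{proof}
The edges of the Bass--Serre tree are the cosets $gC$, and each has one vertex $gG_i$ of each type $i$. We say that $u=gD$ lies over the edge $gC$. Extend $\phi_i$ by zero to $G$ and put $k_i(gD,g'D)=\phi_i(g^{-1}g')$. If $k_i(u,u')\neq0$, then $u$ and $u'$ lie over distinct edges that share their vertex of type $i$. By admissibility, each of $u,u'$ is then determined by the other one and by the edge over which it lies.

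Fix one of the two alternating sequences $i_1,\dots,i_l$, and let $\Phi'$ be the corresponding part of $\Phi$. The decompositions of $g^{-1}g'$ in the statement correspond, up to the action of $D$, to the non-zero terms of
\begin{equation}\label{eq=paths}
\Phi'(g^{-1}g')=\sum_{u_1,\dots,u_{l-1}}\ \prod_{t=1}^lk_{i_t}(u_{t-1},u_t),\qquad u_0=gD,\ u_l=g'D .
\end{equation}
In a non-zero term, the edges $f_t$ below $u_t$ form the geodesic from $gC$ to $g'C$. So there is at most one such term, and $\Phi'$ is well defined.

Fix an end of the tree, and let $f^+$ be the edge that follows $f$ in the direction of this end. Call the step $t$ ascending if $f_t=f_{t-1}^+$, and descending if $f_{t-1}=f_t^+$. Along a geodesic there is exactly one $t$ such that all earlier steps are ascending and all later steps are descending, namely the step through the vertex closest to the end. We split \eqref{eq=paths} according to this $t$. The points $u_1,\dots,u_{t-1}$, if they exist, are determined by $g$. Likewise $u_t,\dots,u_{l-1}$ are determined by $g'$. Therefore
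\[
\Phi'(g^{-1}g')=\sum_{t=1}^la_t(g)\,k_{i_t}(\alpha_t(g),\beta_t(g'))\,b_t(g'),
\]
where $\alpha_t(g)=u_{t-1}$, $\beta_t(g')=u_t$, $|a_t|\leq R^{t-1}$ and $|b_t|\leq R^{l-t}$. Here $a_t$ or $b_t$ is zero when the corresponding points do not exist. We conclude by \eqref{eq=pullback}.
\end{proof}

\begin{corollary}\label{cor=amalgam}
Let $p$ be an even integer, and let $C$ be the increasing union of finite subgroups $D_n$. Assume that for $i=0,1$ there are finitely supported $D_n$-admissible functions $\phi_{i,n}$ on $G_i$, bounded in $\MS$, that converge pointwise to $1$ on $G_i\setminus C$. Then $1\in\cA_p(G)$.
\end{corollary}
\begin{proof}
Let $|g|$ be the number of letters in a reduced decomposition of $g$, with $|g|=0$ on $C$. For fixed $l\geq1$, Proposition \ref{prop=amalgam} gives a bounded sequence of finitely supported functions that converges pointwise to $1_{|g|=l}$. For $l=0$ we use $1_{D_n}$. So $1_{|g|=l}\in\cA_p(G)$ for all $l$.

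Now $|g|$ is the distance between the midpoints of the edges $C$ and $gC$. By Lemma \ref{lemma=tree}, the series $r^{|g|}=\sum_lr^l1_{|g|=l}$ converges in $\MS$ for $0<r<1$. Hence $r^{|g|}\in\cA_p(G)$ by Lemma \ref{lemma=closure}. This function is positive definite, so it has norm $1$. Let $r\to1$ and apply Lemma \ref{lemma=closure} again.
\end{proof}

\section{Estimates on nuclear norms}\label{Sect=nuclear}

Throughout this section $2<p<\infty$. We give two ways to make $\nu_{p,d}$ small, and a way to pass from $\nu_{p,d}$ to $\nu_p$.

\begin{lemma}\label{lemma=test}
Let $x,y\in\C[G]$ and $w(g)=x(g)\overline{y(g)}$. If $\supp x\cup\supp y$ injects in a quotient of $G$ of order at most $d$, then $\nu_{p,d}(w)\leq\|x\|_p\|y\|_{p'}$.
\end{lemma}
\begin{proof}
Let $\pi$ be the regular representation of the quotient, and put $\widetilde x=\sum x(g)g\otimes\pi(g)$, and similarly $\widetilde y$. The map $x\mapsto\widetilde x$ is a $*$-homomorphism that preserves the normalized traces, hence the $L^p$-norms. Moreover $\langle(T\otimes\id)\widetilde x,\widetilde y\rangle=w[T]$.
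\end{proof}

The first estimate is of the kind that underlies the rigidity of $\SL_3$ in \cite{Laf}, \cite{LafSal}. We put
\[
\delta_p(m)=2^{1-m(1/2-1/p)},\qquad d(m)=2^{2m+1}.
\]

\begin{lemma}\label{lemma=commutator}
Let $U,V$ be finite subgroups of $G$ and let $z\in G$ be an element of order $2$ that normalizes $V$. Assume that there are commuting involutions $a_1,\dots,a_m\in U$ and commuting involutions $b_1,\dots,b_m\in V$, all commuting with $z$, such that $[a_i,b_j]=z^{\delta_{ij}}$. Then
\[
\nu_{p,d(m)}(e_Ue_V(1-z))\leq\delta_p(m).
\]
\end{lemma}
\begin{proof}
Let $U_0=\langle a_i\rangle$, $V_0=\langle b_i\rangle$ and $x=e_{U_0}e_{V_0}(1-z)$. Then $e_Ue_V(1-z)=e_Uxe_V$, so it suffices to estimate $x$. We work in the extraspecial group $P=\langle U_0,V_0\rangle$, of order $d(m)$. Every $b\neq1$ in $V_0$ is conjugate to $bz$ by an element of $U_0$, so that $e_{U_0}be_{U_0}(1-z)=0$. Hence $xx^*=2^{2-m}e_{U_0}\frac{1-z}2$ is a multiple of a projection of trace $2^{-m-1}$, and $\|x\|_p=2^{1-m/2-(m+1)/p}$. The function $y=1$ on $P$ has $\|y\|_{p'}=2^{(2m+1)/p}$. Apply Lemma \ref{lemma=test}.
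\end{proof}

The identity $1-gh=(1-h)+(1-g)h$ and \eqref{eq=nu} give the following. If each element of a finite group $K$ is a product of at most $l$ elements $g$ that satisfy $\nu_{p,d}(w(1-g))\leq\delta$, then
\begin{equation}\label{eq=absorb}
\nu_{p,d}(w-we_K)\leq l\delta .
\end{equation}

For the second estimate, let $F_q$ be the free product of $q\geq3$ copies of $\Z/2$, with its word length $|\cdot|$. Let $P_N$ be the Fourier multiplier with symbol $1_{|g|=N}$. Theorem \ref{Thm-Spheres} says that, for each $p>2$, the norms of $P_N$ on $L^p(\cL F_q)$ are unbounded when $q$ and the odd integer $N$ vary.

\begin{lemma}\label{lemma=free}
For every $j\geq1$ there are $q\geq3$, an odd $N$ and an integer $R$ with the following property. For each $p\in[2+1/j,2+j]$ there is $w\in\C[F_q]$ with
\[
\sum_{|g|=N}w(g)=1,\qquad\|w\|_{\ell^1}\leq R,\qquad\nu_{p,R}(w)\leq2^{-j}.
\]
\end{lemma}
\begin{proof}
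Choose $q$ and $N$ such that $P_N$ has norm greater than $2^j$ on $L^{2+1/j}$. By interpolation with $L^2$, the same holds for all larger $p$. So for each $p$ in the interval there are $x,y\in\C[F_q]$ with $\langle P_Nx,y\rangle=1$ and $\|x\|_p\|y\|_{p'}<2^{-j}$. The last condition is open in $p$, so finitely many pairs $(x,y)$ suffice. As $F_q$ is residually finite, Lemma \ref{lemma=test} applies to all of them with the same $d$.
\end{proof}

Finally we remove the matrix coefficients by an averaging argument, in the spirit of \cite{Sza}.

\begin{lemma}\label{lemma=average}
Let $Q$ be a finite group whose non-trivial irreducible representations have dimension at least $d$. For $w\in\C[G]$ we have, in $G\times Q$,
\[
\nu_p(we_Q)\leq\nu_{p,d}(w)+\|w\|_{\ell^1}/|Q| .
\]
\end{lemma}
\begin{proof}
Let $T$ be a contraction on $L^p(\cL(G\times Q))$, and let $\overline T(x)$ be the average of $a^{-1}T(axb)b^{-1}$ over $a,b\in Q$. Then $(we_Q)[T]=w[\overline T]$. The contraction $\overline T$ is bimodular over $\cL Q=\bigoplus_\pi M_{d_\pi}$. Hence $\overline T=\bigoplus_\pi T_\pi\otimes\id_{M_{d_\pi}}$ for operators $T_\pi$ on $L^p(\cL G)$, and
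\[
w[\overline T]=\sum_\pi\frac{d_\pi^2}{|Q|}\,w[T_\pi].
\]
For $\pi$ non-trivial, $|w[T_\pi]|\leq\nu_{p,d}(w)$. For $\pi$ trivial, $|w[T_\pi]|\leq\|w\|_{\ell^1}$.
\end{proof}

The lemma applies to $Q=\SL_{2m+3}(\F_2)$ and $d=d(m)$. Indeed, this group is simple and contains $\F_2^{2m+2}\rtimes\SL_{2m+2}(\F_2)$, which permutes the non-trivial characters of $\F_2^{2m+2}$ transitively. So its non-trivial irreducible representations have dimension at least $2^{2m+2}-1$.

\section{The building blocks}\label{Sect=blocks}

We construct the groups from which the two factors of the amalgam are made.

\subsection{Producing a central subgroup}

\begin{dfn}
An \emph{$m$-block} is a group $G$ with AP, together with a finite subgroup $X$, a central subgroup $Z\simeq(\Z/2)^{m^2}$ with $X\cap Z=1$, and an element $s$ of order $2$. Its \emph{cost} is
\[
c_p(G)=\nu_{p,d(m)}\big(e_X\,s\,e_X(1-e_Z)\big),\qquad2<p<\infty .
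\]
\end{dfn}

Part (b) of the next proposition is where Schur and Fourier multipliers are separated. It says that $e_Xse_X$ is close to $e_Xse_Xe_Z$ in nuclear norm, although a Schur multiplier of bounded norm tells them apart.

\begin{prop}\label{prop=blocks}
\begin{enumerate}[(a)]
\item For every $m$ there is an $m$-block with $X\simeq(\Z/2)^{m^3}$ and $c_p(G)\leq\delta_p(m)$ for all $2<p<\infty$.
\item For every $j\geq1$ there are an integer $R_j$ and a finite group $K_j$ such that, for every $m\geq R_j$, there is an $m$-block with $X\simeq(\Z/2)^{m^3}\times K_j$ and
\[
c_p(G)\leq2^{1-j}+R_j\delta_p(m)\qquad\text{for }p\in[2+1/j,2+j].
\]
Moreover, this block contains a subset $S$ such that $s\in S$, $XSX=S$, $zS\cap S=\emptyset$ for all $z\in Z\setminus\{1\}$, and $\|1_S\|_{\MS}\leq4C_p$ for all $1<p<\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
We prove (b) in four steps and indicate (a) at the end. Let $q$, $N$ and $R_j=R$ be given by Lemma \ref{lemma=free}. Let $\cT$ be the Cayley tree of $F_q$, with base vertex $o$.

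\emph{Step 1: a group acting on $\cT$.} We use one of Le Boudec's groups with almost prescribed local action \cite{LeB}. Colour the edges of $\cT$ by the generators of $F_q$, indexed by $\Z/q$. An automorphism $g$ of $\cT$ induces a permutation $\sigma(g,v)$ of the colours at each vertex $v$. Let $H$ be the group of those $g$ for which $\sigma(g,v)$ is a translation of $\Z/q$ for all but finitely many $v$. It contains $F_q$.

A translation is determined by its value at one point. So, for $r\ge1$, each automorphism of the ball of radius $r$ around $o$ has a unique extension $g$ such that $\sigma(g,v)$ is a translation whenever $d(o,v)\geq r$. It follows that the stabilizer $H_o$ is locally finite and transitive on each sphere around $o$.

The group $H$ has AP. To see this, let $\Pi$ be the restricted product over $v\in\cT$ of copies of $\mathrm{Sym}(\Z/q)$, relative to the subgroups of translations. It is an increasing union of compact open subgroups, hence amenable. The map $g\mapsto((\sigma(g,g^{-1}v))_v,g)$ embeds $H$ in $\Pi\rtimes\Aut(\cT)$, compare \cite{LeB2}. The image is discrete, since it meets the compact open subgroup $(\Z/q)^{\cT}\rtimes\Aut(\cT)_o$ in a finite group.

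As $N$ is odd, there is an involution $h\in F_q$ of length $N$. The finitely many elements of $F_q$ of length $N$ all lie in $H_ohH_o$. Hence there is a finite subgroup $K=K_j$ of $H_o$ with
\begin{equation}\label{eq=doublecoset}
\{g\in F_q:|g|=N\}\subset KhK .
\end{equation}

\emph{Step 2: the block.} Let $Z$ be the ring $\F_2^{m^2}$ with the pointwise product, $V=Z^m$, and $\beta(\xi,\eta)=\sum_i\xi_i\eta_i\in Z$ for $\xi,\eta\in V$. Let $L$ be the free product of copies $V_v$ of the group $V$, indexed by the vertices $v$ of $\cT$. For $a\in L$, let $(\overline a_v)_v$ be its image in $\bigoplus_vV$. The formula
\[
\omega(a,b)=\sum_{d(v,v')\neq N}\beta(\overline a_v,\overline b_{v'})
\]
defines a symmetric $H$-invariant bicharacter $L\times L\to Z$. Let $\cN=L\times L\times Z$ with the product
\[
(a,b,z)(a',b',z')=(aa',bb',z+z'+\omega(a',b)).
\]
We keep the notation $V_v$ in the first copy of $L$, and write $V_v'$ in the second. Thus $V_v$ and $V'_{v'}$ commute if $d(v,v')=N$, and otherwise their commutator is given by $\beta$. The map $\theta(a,b,z)=(b,a,z+\omega(a,b))$ is an automorphism of order $2$. It exchanges $V_v$ and $V'_v$, fixes $Z$ pointwise, and commutes with the action of $H$. We put
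\[
G=\cN\rtimes(H\times\langle\theta\rangle),\qquad X=V_o\times K,\qquad s=\theta h .
\]
The group $L$ is an extension of an abelian group by a free group. So $G$ has AP, and it is an $m$-block.

\emph{Step 3: the cost.} Fix $z\neq1$ in $Z$. For $g\in F_q$ we have
\[
e_X\theta ge_X(1-z)=e_K\,e_{V_o}e_{V'_{go}}(1-z)\,\theta g\,e_K .
\]
Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of the $Z$-module $V$. If $|g|\neq N$, Lemma \ref{lemma=commutator} applies with $a_i=z\epsilon_i\in V_o$ and $b_i=\epsilon_i\in V'_{go}$. It gives
\begin{equation}\label{eq=offsphere}
\nu_{p,d(m)}(e_X\theta ge_X(1-z))\leq\delta_p(m).
\end{equation}
If $|g|=N$, then $e_X\theta ge_X=e_Xse_X$ by \eqref{eq=doublecoset}. So with $w$ as in Lemma \ref{lemma=free},
\[
e_Xse_X=e_X\theta we_X-\sum_{|g|\neq N}w(g)\,e_X\theta ge_X .
\]
Multiply by $1-z$ and use \eqref{eq=nu}, \eqref{eq=offsphere} and $d(m)\geq R_j$. This gives $\nu_{p,d(m)}(e_Xse_X(1-z))\leq2^{1-j}+R_j\delta_p(m)$. Averaging over $z\in Z$ bounds the cost.

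\emph{Step 4: the Schur multiplier.} Let $S$ be the union of the sets $V_oV'_{go}\,g\theta$, over all $g\in H$ with $d(o,go)=N$. It contains $s$ and is invariant under $X$ on both sides. Elements of $V_oV'_{go}$ have third coordinate $0$ in $\cN$, so $zS\cap S=\emptyset$ for $z\neq1$.

It remains to bound the indicator function of $S\theta\subset\cN\rtimes H$. Consider a row index $\gamma=(a,b,z)g$ and a column index $\gamma'=(a',b',z')g'$, and put $x=go$, $y=g'o$. Then $\gamma^{-1}\gamma'\in S\theta$ if and only if $d(x,y)=N$ and the cosets $(a,b,z)V_x$ and $(a',b',z')V_y'$ meet. This amounts to four conditions:
\[
\text{(1) }d(x,y)=N,\quad\text{(2) }b\in b'V_y,\quad\text{(3) }a'\in aV_x,\quad\text{(4) }z'=z+\omega(a^{-1}a',b).
\]
Let $a_x$ be the shortest element of $aV_x$ in the free product $L$. It depends only on $\gamma$. Condition (3) holds if and only if exactly one of the following holds.
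\begin{itemize}
\item[(3a)] $a'=a_x$.
\item[(3b)] The last letter $\xi$ of $a'$ belongs to $V_x$, and $a'\xi^{-1}=a_x$.
\end{itemize}
Each of these is an equality between a function of $\gamma$ and a partially defined function of $\gamma'$. In the same way, the indicator function of (2) is a sum of two equality kernels.

In case (3a), condition (4) reads $z+\omega(a^{-1}a_x,b)=z'$. In case (3b), conditions (1) and (2) imply $\omega(\xi,b)=\omega(\xi,b')$, because $\omega$ vanishes on $V_x\times V_y$. Condition (4) then reads
\[
z+\omega(a^{-1}a_x,b)=z'+\omega(\xi,b').
\]
In both cases the left side depends only on $\gamma$ and the right side only on $\gamma'$. So $1_{S\theta}(\gamma^{-1}\gamma')$ is the product of $1_{d(x,y)=N}$ with two factors, each a sum of two equality kernels. By Lemma \ref{lemma=tree} and \eqref{eq=pullback}, its norm is at most $4C_p$.

For (a), carry out Step 2 with $\cT$ reduced to a point, $H$ trivial and $N=1$. Then $s=\theta$, and the bound on the cost is \eqref{eq=offsphere} for $g=1$.
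\end{proof}

\subsection{Producing a large finite group}
The next proposition turns a small abelian group $Z$ into a large group that commutes with $Z$.

\begin{prop}\label{prop=amplifier}
Let $k\geq2$ and $m\geq1$. There is a finite group $E$ with subgroups $U$, $W$ and $Z\times J$ such that
\begin{enumerate}[(a)]
\item $Z\simeq(\Z/2)^{m^2}$, $J\simeq\SL_{k^2}(\F_2)$, and $U$ embeds in $\SL_{(2m+1)k}(\F_2)$;
\item $U\cap(Z\times J)=1$;
\item $\nu_{p,d(m)}(e_Ue_Z-e_Ue_Ze_We_J)\leq(mk^2+k^4)\delta_p(m)$ for all $2<p<\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Take disjoint sets $I,I'$ of size $m$ and $I_0=\{1,\dots,k\}^2$. We use the letters $\sigma\in I$, $\sigma'\in I'$ and $i,j\in I_0$. Let $E_0$ be the special linear group over $\F_2$ on the index set $I'\sqcup I_0\sqcup I$, with elementary matrices $u_{\cdot\cdot}$. Define
\[
Z=\langle u_{\sigma\sigma'}\rangle,\qquad W=\langle u_{i\sigma'}\rangle,\qquad J=\langle u_{ij}\rangle .
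\]
Then $ZW$ is abelian, and $J$ normalizes $W$ and commutes with $Z$.

Let $U$ be the group of matrices over $\F_2$ of the form
\[
\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix},\qquad a=(a_{\sigma'})_{\sigma'},\quad b=(b_\sigma)_\sigma,\quad c=(c_{\sigma'\sigma})_{\sigma',\sigma},
\]
where all $a_{\sigma'},b_\sigma,c_{\sigma'\sigma}$ are $k\times k$ matrices. Send such a matrix to the unipotent element of $E_0$ whose off-diagonal entries are $a_{\sigma'}(r,t)$ in position $(\sigma',(r,t))$, $b_\sigma(t,r)$ in position $((r,t),\sigma)$, and $\Tr\,c_{\sigma'\sigma}$ in position $(\sigma',\sigma)$. This is a homomorphism $\pi:U\to E_0$, because $\Tr(a_{\sigma'}b_\sigma)=\sum_{r,t}a_{\sigma'}(r,t)b_\sigma(t,r)$. The $u_{i\sigma}$ lift to commuting involutions of $U$, and so do the $u_{\sigma'j}$.

We put $E=E_0\times U$. We embed $U$ by $u\mapsto(\pi(u),u)$, and $Z,W,J$ in the first factor. Then (a) and (b) hold. Commutators between $U$ and the first factor can be computed in $E_0$.

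For $z=u_{i\sigma'}$, apply Lemma \ref{lemma=commutator} with $V=Z$, the lifts of $(u_{i\sigma})_\sigma$ and the elements $(u_{\sigma\sigma'})_\sigma$. By \eqref{eq=absorb},
\[
\nu_{p,d(m)}(e_Ue_Z-e_Ue_{ZW})\leq mk^2\delta_p(m).
\]
For $z=u_{ij}$, apply it with $V=ZW$, the lifts of $(u_{\sigma'j})_{\sigma'}$ and the elements $(u_{i\sigma'})_{\sigma'}$. By Gaussian elimination, each element of $J$ is a product of at most $k^4$ elementary matrices. So
\[
\nu_{p,d(m)}(e_Ue_{ZW}-e_Ue_{ZW}e_J)\leq k^4\delta_p(m).\qedhere
\]
\end{proof}

\section{The group}\label{Sect=group}

We now assemble the pieces and prove Theorem \ref{Thm-Main}.

\subsection{Construction}
Let $n_0$ be a large absolute constant. For $n\geq n_0$, put $m_n=n^3$ and $Q_n=\SL_{2m_n+3}(\F_2)$. Choose $n_0<n_1<n_2<\cdots$ with $n_j\geq\max(R_j,|K_j|)$ for $j\geq1$. Let $(G_n,X_n,Z_n,s_n)$ be the $m_n$-block given by Proposition \ref{prop=blocks}(b) if $n=n_j$ for some $j\geq1$, and by Proposition \ref{prop=blocks}(a) otherwise. Put
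\[
Y_n=X_n\times Q_n,\qquad D_n=\Big(\prod_{n_0\leq i<n}Y_i\times Z_i\Big)\times Y_n,\qquad C=\bigcup_nD_n .
\]

Let $B$ be the subgroup of $\prod_n(G_n\times Q_n)$ generated by the direct sum and by the involution $s=(s_n)_n$. It contains $C$. The direct sum has index $2$ in $B$, so $B$ has AP.

Let $E_n,U_n,W_n,J_n$ be given by Proposition \ref{prop=amplifier} with $k=2^n$ and $m=m_n$. We identify the subgroup $Z$ of $E_n$ with $Z_n$. The group $Y_n\times U_n$ embeds in $\SL_r(\F_2)$ for
\[
r=(n^9+1)+n+(2n^3+3)+(2n^3+1)2^n .
\]
So if $n_0$ is large enough, we can fix embeddings $Y_{n+1}\times U_{n+1}\subset J_n=\SL_{4^n}(\F_2)$ for all $n\geq n_0$.

We define finite groups $A_n\supset D_n\times U_n$ by induction, starting with $A_{n_0}=D_{n_0}\times U_{n_0}$. The amalgamated free product of $A_n$ and $D_n\times E_n$ over $D_n\times U_n$ is virtually free, hence residually finite. Let $A_{n+1}$ be a finite quotient in which the union of the two factors injects. It contains
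\[
D_{n+1}\times U_{n+1}=D_n\times Z_n\times Y_{n+1}\times U_{n+1}\subset D_n\times E_n .
\]
By Proposition \ref{prop=amplifier}(b), $A_n\cap D_{n+1}=D_n$. Hence the locally finite group $A=\bigcup_nA_n$ contains $C$, and by induction
\begin{equation}\label{eq=intersection}
A_n\cap C=D_n .
\end{equation}
We put $\widetilde\Gamma=A\ast_CB$.

\subsection{The obstruction}

\begin{prop}\label{prop=chain}
The group $\widetilde\Gamma$ satisfies the hypothesis of Lemma \ref{lemma=criterion}.
\end{prop}
\begin{proof}
Define probability measures on $A$ by $\mu_{n_0}=e_{Y_{n_0}}e_{U_{n_0}}$ and $\mu_{n+1}=\mu_ne_{Z_n}e_{W_n}e_{J_n}$. Then $\mu_n$ is right invariant under $Y_n\times U_n$. Put
\[
w_n=\mu_n\,s\,\mu_n^*,\qquad w_n'=\mu_ne_{Z_n}\,s\,e_{Z_n}\mu_n^* .
\]
Since $w_n$ is an average of translates of $e_{Q_n}$, its maximum is at most $1/|Q_n|$.

Fix $2<p<\infty$. Write $s=s_ns'$, where $s'\in B$ commutes with $G_n\times Q_n$. Then
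\[
w_n-w_n'=\mu_n\cdot e_{X_n}s_ne_{X_n}(1-e_{Z_n})\,e_{Q_n}\cdot s'\mu_n^* .
\]
By \eqref{eq=nu} and Lemma \ref{lemma=average}, applied in $G_n\times Q_n$,
\[
\nu_p(w_n-w_n')\leq c_p(G_n)+2/|Q_n| .
\]
Similarly, $\mu_ne_{Z_n}-\mu_{n+1}=\mu_n(e_{U_n}e_{Z_n}-e_{U_n}e_{Z_n}e_{W_n}e_{J_n})e_{Q_n}$. We apply Lemma \ref{lemma=average} in $E_n\times Q_n\subset A$ and use Proposition \ref{prop=amplifier}(c). By \eqref{eq=nu},
\[
\nu_p(w_n'-w_{n+1})\leq2\nu_p(\mu_ne_{Z_n}-\mu_{n+1})\leq2(n^34^n+16^n)\delta_p(n^3)+4/|Q_n| .
\]
This is summable. So is $c_p(G_n)$. Indeed $c_p(G_n)\leq\delta_p(n^3)$ for the blocks of type (a), and $c_p(G_{n_j})\leq2^{1-j}+n_j\delta_p(n_j^3)$ as soon as $p\in[2+1/j,2+j]$.
\end{proof}

\subsection{The Schur multipliers}

\begin{prop}\label{prop=schur}
For every even integer $p$, we have $1\in\cA_p(\widetilde\Gamma)$.
\end{prop}
\begin{proof}
We check the hypothesis of Corollary \ref{cor=amalgam} along the indices $n=n_j$, $j\geq1$. On $A$ we take the indicator function of $A_n\setminus D_n$. It has norm at most $2$, is $D_n$-admissible by \eqref{eq=intersection}, and converges to $1$ on $A\setminus C$.

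Let $S_n\subset G_n$ be the set in Proposition \ref{prop=blocks}(b). Let $\Omega_n$ be the set of $b=(b_i)_i\in B$ such that
\begin{itemize}
\item either $b_n\in Y_n$ and $b_i=1$ for all $i>n$,
\item or $b_n\in S_n\times Q_n$ and $b_i=s_i$ for all $i>n$.
\end{itemize}
There is no condition on the $b_i$ with $i<n$. Every element of $B$ belongs to $\Omega_n$ for $n$ large. The set $\Omega_n$ is invariant under $D_n$ on both sides, and $\Omega_n\cap C=D_n$. Its first part is a subgroup, and its second part is a translate of the preimage of $S_n$ in $\prod_{i\leq n}(G_i\times Q_i)$. So the indicator function of $\Omega_n\setminus C$ has norm at most $2+4C_p$.

This function is $D_n$-admissible. Indeed, assume that $b$ and $bc$ belong to $\Omega_n$, with $c\in C$. As $c$ has finitely many non-trivial coordinates, $b$ and $bc$ lie in the same part of $\Omega_n$, and $c_i=1$ for $i>n$. Write $c_n=yz$ with $y\in Y_n$ and $z\in Z_n$. Both $Y_n$ and $S_n\times Q_n$ are $Y_n$-invariant and disjoint from their translates by non-trivial elements of $Z_n$. So $z=1$ and $c\in D_n$. The same argument applies on the left.

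Since $B$ has AP, there are finitely supported functions $\psi_n$ on $B$, of norm at most $2$, that converge pointwise to $1$. We can take them $D_n$-invariant on both sides: choose a function close to $1$ on a large $D_n$-invariant finite set, and average it over $D_n\times D_n$. The functions $\psi_n1_{\Omega_n\setminus C}$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Main}]
By Proposition \ref{prop=chain} and Lemma \ref{lemma=criterion}, a finitely generated subgroup $\Gamma$ of $\widetilde\Gamma$ satisfies \eqref{item=Fourier}. Let $(\Theta_k)$ be an increasing sequence of finite sets with union $\Gamma$. By Proposition \ref{prop=schur} and Lemma \ref{lemma=closure}, there is a finitely supported function on $\widetilde\Gamma$ that equals $1$ on $\Theta_k$ and has norm at most $1+1/k$ in $M\cS_{2k}$. Let $\phi_k$ be its restriction to $\Gamma$. By the monotonicity of the norms in $p$, the sequence $(\phi_k)$ satisfies \eqref{item=Schur}.

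Finally, $A$ and $B$ have AP and are therefore exact \cite[Section 12.4]{BroOza}. Exactness passes to amalgamated free products \cite{Dyk} and to subgroups.
\end{proof}

\section{Words of fixed length}\label{Sect=spheres}

It remains to prove the result used in Lemma \ref{lemma=free}. Recall that $F_q$ is the free product of $q$ copies of $\Z/2$, and that $P_N$ is the projection onto the words of length $N$.

\begin{thm}\label{Thm-Spheres}
For every $2<p<\infty$, the supremum of $\|P_N\|_{B(L^p(\cL F_q))}$ over all $q\geq3$ and all odd $N$ is infinite.
\end{thm}

Radial functions prove this for $p>3$ \cite{BozFen06}. To reach every $p>2$, we multiply many free copies of a radial function. The singular values of such a product are governed by the $L^4$-norm of one factor, and so a gap in $L^4$ becomes a gap in every $L^p$.

By interpolation with $L^2$ we may assume $p<4$. We may also ignore the parity of $N$, since multiplication by a new free generator is an isometry that increases lengths by $1$.

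\subsection{Reduction to semicircular elements}
Let $U_l$ be the Chebyshev polynomials, $U_l(2\cos t)=\sin((l+1)t)/\sin t$. They are orthonormal for the semicircle law, and $U_kU_l=\sum_{i=0}^{\min(k,l)}U_{k+l-2i}$. In particular, in the $L^p$-spaces of that law,
\begin{equation}\label{eq=chebyshev}
\|U_l\|_4^4=l+1,\qquad\|U_{l+2}-U_l\|_\infty\leq2 .
\end{equation}
Let $s_1,\dots,s_n$ be free standard semicircular elements. The products $U_{l_n}(s_n)\cdots U_{l_1}(s_1)$ with all $l_i\geq1$ are orthonormal. We call $\sum l_i$ the degree of such a product. Let $y$ be a finite linear combination of them, and let $x$ be its part of degree $N$. Then
\begin{equation}\label{eq=reduction}
\sup_q\|P_N\|_{B(L^p(\cL F_q))}\geq\|x\|_p/\|y\|_p .
\end{equation}
Indeed, $\chi_l=q^{-l/2}\sum_{|g|=l}g$ satisfies $\chi_1^2=\chi_2+1$ and $\chi_1\chi_l=\chi_{l+1}+(1-1/q)\chi_{l-1}$ for $l\geq2$. So $\chi_l$ is a polynomial in $\chi_1$, and this polynomial converges to $U_l$ as $q\to\infty$. Moreover $\|\chi_1\|\leq2$, and the law of $\chi_1$ converges to the semicircle law. Replace $U_l(s_i)$ by the copy of $\chi_l$ in the $i$-th factor of $F_{nq}=F_q\ast\cdots\ast F_q$. The degree becomes the word length, and the $L^p$-norms converge as $q\to\infty$.

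\subsection{The test elements}
Let $M\geq2$ be an integer. In what follows $c,C$ are positive constants that depend neither on $M$ nor on $n$, while $C_M$ may depend on $M$. We identify $\T$ with $[-\pi,\pi]$ and integrate against Haar probability measures.

Fix a non-zero smooth even function $\eta\geq0$ supported in $[-\pi/4,\pi/4]$. Let $a_j$ be proportional to $\widehat\eta(j)^2$ for $|j|<M$ and zero otherwise, normalized by $a_j\geq0$ and $\sum a_j^2=1$. Then $a_0,a_1\geq c$ and $\sum(1+j^2)a_j\leq C$. As $\eta\ast\eta$ vanishes for $|t|\geq\pi/2$, the polynomial $a(t)=\sum a_je^{ijt}$ satisfies $|a(t)|\leq C/M$ there. Put
\[
f(t)=\sum_ja_je^{ijt}U_{2M+2j},\qquad\rho(t)=\sum_ja_j^2e^{ijt}.
\]
By \eqref{eq=chebyshev}, $\|f(t)-a(t)U_{2M}\|_\infty\leq C$. Therefore
\begin{equation}\label{eq=fourth}
\|f(t)\|_4^4\leq CM\ \text{ for all }t,\qquad\|f(t)\|_4^4\leq C\ \text{ for }|t|\geq\pi/2 .
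\end{equation}
Let $f_i(t)$ be the polynomial $f(t)$ evaluated at $s_i$, and let $\xi_n(t)=f_n(t)\cdots f_1(t)$. Then $\xi_n(t)=\sum_ke^{ikt}x_k$, where $x_k$ has degree $2nM+2k$. We put
\[
x=\int\xi_n(t)\,dt=x_0,\qquad y=2\int_{|t|\geq\pi/2}\xi_n(t)\,dt .
\]
So $x$ is the part of $y$ of degree $2nM$.

\begin{lemma}\label{lemma=moments}
If $n$ is large enough in terms of $M$, then
\[
\|y\|_2^2\leq\frac C{\sqrt n},\qquad\|y\|_4^4\leq\frac C{\sqrt n},\qquad\|x\|_4^4\geq\frac{cM}{\sqrt n},\qquad\|x\|_6^6\leq\frac{CM^2}{\sqrt n}.
\]
\end{lemma}
\begin{proof}
The function $\rho$ is real and even. Since $a_0,a_1\geq c$, we have $|\rho(t)|\leq e^{-ct^2}$, and so $\int|\rho|^k\leq C(k+1)^{-1/2}$. We write $\rho_{uv}=\rho(t_u-t_v)$. If $uv$ runs over the edges of a forest with at most six vertices, then
\begin{equation}\label{eq=forest}
\int\prod_{uv}|\rho_{uv}|^{k_{uv}}\leq C\prod_{uv}(k_{uv}+1)^{-1/2}.
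\end{equation}
For any other graph we may discard edges, because $|\rho|\leq1$.

Let $\pi_n(k)$ be the $k$-th Fourier coefficient of $\rho^n$. It is the law at time $n$ of the random walk with steps distributed as $(a_j^2)$. We have $\|x_k\|_2^2=\pi_n(k)\leq Cn^{-1/2}$. As $y=\sum b_kx_k$ with $\sum|b_k|^2=2$, the first estimate follows.

For the others, consider the mixed moments
\[
m_n(t_1,\dots,t_{2r})=\tau\big(\xi_n(t_1)\xi_n(t_2)^*\cdots\xi_n(t_{2r-1})\xi_n(t_{2r})^*\big).
\]
We have $m_n(t_1,t_2)=\rho_{12}^n$. In general $m_n=\tau(A_1B_1\cdots A_rB_r)$, where
\[
A_i=\xi_{n-1}(t_{2i-1})\xi_{n-1}(t_{2i})^*,\qquad B_i=f_n(t_{2i})^*f_n(t_{2i+1}),\qquad t_{2r+1}=t_1 .
\]
The $A_i$ are free from the $B_i$. We expand $m_n$ in the moments of the $A_i$ and the free cumulants $\kappa$ of the $B_i$, see \cite[Theorem 14.4]{NicSpe}.

\emph{Fourth moments.} For $r=2$ the expansion reads
\[
m_n=\rho_{23}\rho_{41}m_{n-1}+\kappa_2\,(\rho_{12}\rho_{34})^{n-1},\qquad\kappa_2=\tau(B_1B_2)-\tau(B_1)\tau(B_2).
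\]
The function $\kappa_2$ of $t_1,\dots,t_4$ does not depend on $n$. Hence
\begin{equation}\label{eq=m4}
m_n(t_1,\dots,t_4)=(\rho_{23}\rho_{41})^n+\kappa_2\sum_{i+j=n-1}(\rho_{23}\rho_{41})^i(\rho_{12}\rho_{34})^j .
\end{equation}
By \eqref{eq=fourth} and H\"older's inequality, $|\kappa_2|\leq CM$ everywhere, and $|\kappa_2|\leq C$ if all $|t_u|\geq\pi/2$. In each term of the sum we apply \eqref{eq=forest} to the two edges with the larger exponent and one further edge. This gives
\[
\|y\|_4^4\leq\frac Cn+C\sum_{i+j=n-1}\frac1{n\sqrt{\min(i,j)+1}}\leq\frac C{\sqrt n}.
\]

Next, $\|x\|_4^4$ is the integral of \eqref{eq=m4} over $\T^4$. By the product formula for the $U_l$, all Fourier coefficients of $\kappa_2$ are non-negative, and its constant coefficient is $a_0^4(\|U_{2M}\|_4^4-1)=2Ma_0^4$. The Fourier coefficients of $\rho$ are non-negative too. Therefore
\[
\|x\|_4^4\geq2Ma_0^4\sum_{i+j=n-1}\int(\rho_{23}\rho_{41})^i(\rho_{12}\rho_{34})^j=2Ma_0^4\sum_{i+j=n-1}\sum_k\pi_i(k)^2\pi_j(k)^2 .
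\]
The walk is symmetric and aperiodic, with variance in $[c,C]$. By the local limit theorem, for $n$ large we have $\pi_i(k)\geq cn^{-1/2}$ whenever $n/3\leq i\leq n$ and $|k|\leq\sqrt n$. This proves the third estimate.

\emph{Sixth moment.} For $r=3$ the expansion reads
\begin{align*}
m_n(t_1,\dots,t_6)={}&\rho_{23}\rho_{45}\rho_{61}\,m_{n-1}(t_1,\dots,t_6)+\kappa_3(B_1,B_2,B_3)(\rho_{12}\rho_{34}\rho_{56})^{n-1}\\
&+\sum_{\mathrm{cyc}}\kappa_2(B_1,B_2)\,\rho_{61}\,\rho_{34}^{n-1}\,m_{n-1}(t_1,t_2,t_5,t_6),
\end{align*}
where the last sum is over the three shifts of the indices by $0$, $2$ and $4$. Here $|\kappa_2|\leq CM$ and $|\kappa_3|\leq C_M$. Consider the products over three distinct perfect matchings,
\[
R_0=|\rho_{23}\rho_{45}\rho_{61}|,\qquad R_1=|\rho_{34}\rho_{25}\rho_{61}|,\qquad R_2=|\rho_{12}\rho_{34}\rho_{56}| .
\]
We iterate the recursion, insert \eqref{eq=m4} and integrate over $\T^6$. The three shifts give the same integrals, so
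\[
\|x\|_6^6\leq\int R_0^n+C_M\sum_{i+j=n-1}\int R_0^i(R_1^j+R_2^j)+CM^2\sum_{i+j+k=n-2}\int R_0^iR_1^jR_2^k .
\]
In each integral we apply \eqref{eq=forest}, starting with the three edges of the matching with the largest exponent. They contribute $Cn^{-3/2}$. In the first sum we add one edge of the other matching, and the total is at most $C_M/n$. In the second sum the union of the three matchings is connected. So we can complete to a spanning tree with one edge of the matching with the second largest exponent, and one edge of either of the two remaining matchings. The integral is then at most $Cn^{-3/2}(u+1)^{-1/2}(v+1)^{-1/2}$, where $u,v$ are the two smaller exponents. Summing over $u,v\leq n$ gives $Cn^{-1/2}$. Altogether $\|x\|_6^6\leq C_M/n+CM^2/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Spheres}]
Let $2<p<4$, and take $n$ as in Lemma \ref{lemma=moments}. By H\"older's inequality,
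\[
\|y\|_p^p\leq(\|y\|_2^2)^{\frac{4-p}2}(\|y\|_4^4)^{\frac{p-2}2}\leq\frac C{\sqrt n},\qquad
\|x\|_p^p\geq\frac{(\|x\|_4^4)^{\frac{6-p}2}}{(\|x\|_6^6)^{\frac{4-p}2}}\geq\frac{cM^{\frac{p-2}2}}{\sqrt n}.
\]
So $\|x\|_p/\|y\|_p\geq cM^{1/2-1/p}$. As $M$ is arbitrary, the theorem follows from \eqref{eq=reduction}.
\end{proof}

\end{document}
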